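\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
{\theoremstyle{definition}\newtheorem{example}{Example}[section]}
\newcommand{\C}{\mathcal C}
\newcommand{\Hi}{\mathcal H}
\newcommand{\Y}{\mathcal Y}
\newcommand{\J}{\mathcal J}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathbb E}
\newcommand{\FF}{\mathbb F}

\begin{document}
\title[Absence of spectral gap in representations of $F$]{On the absence of
spectral gap in the von Neumann algebras generated by R. Thompson's group $F$.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no unitary representation of Thompson's group $F$ generates a von
Neumann algebra containing a full II$_1$ factor with expectation, even after
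amplification. Thus, although $F$ is not amenable, no type II factor that it
generates is full, and every II$_1$ subfactor of $L(F)$ has property $\Gamma$.
We also show that $n$ large Haar unitaries, with arbitrary contractions of
$C^*(F)$ as coefficients, have a sum of norm at most $3n^{3/4}$. Hence the full
$C^*$-algebra of the free group is not a subquotient of $C^*(F)$, and $F$ has no
infinite completely Sidon set. The results hold for all subgroups of $F$, among
them the Brown-Thompson groups.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction.}
Throughout, $F$ is Thompson's group and $\FF_n$ is the free group on $n$
generators. In \cite{Jo} unitary representations of $F$ were built from functors
on the category of forests, and in \cite{AJ} it was shown that for functors with
finite dimensional values the spectral measure of a group element is absolutely
continuous up to finitely many atoms. One would like to know what restrictions
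$F$ imposes on several operators at once, and in an \emph{arbitrary} unitary
representation $\pi$. In other words, which von Neumann algebras can
$\pi(F)''$ be?

An amenable group generates only injective algebras, but $F$ is not amenable
\cite{OAI,KL}. The usual witness of non-injectivity is a \emph{full} II$_1$
factor, one in which averaging by finitely many unitaries has a spectral gap
\cite{Co}. Free group factors, non-amenable solid factors and factors with
property (T) are all full. Our main result, Theorem \ref{main}, says that $F$
never produces such a witness:
\begin{quote}
\emph{for every unitary representation $\pi$ of $F$, no corner of
$\pi(F)''\mathbin{\overline\otimes}B(\ell^2)$ has a conditional expectation
onto a full II$_1$ factor.}
\end{quote}
For free groups the obstruction is quantitative. If $a_1,\dots,a_n$ are
contractions in the full group $C^*$-algebra $C^*(F)$ and the $U_i^{(k)}$ are
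independent Haar unitaries of size $k$, then almost surely
$$\limsup_{k\to\infty}\Big\|\sum_{i=1}^n a_i\otimes U_i^{(k)}\Big\|\le 3n^{3/4}.$$
For a group containing $\FF_2$ the left hand side can equal $n$. So both
statements strengthen the theorem of Brin and Squier \cite{BS} that $F$ does not
contain $\FF_2$. By \cite{GaL}, the absence of free subgroups would not by itself
keep $L(\FF_2)$ out of a group factor.

The closest earlier work is that of Jiang and Wu \cite{JW}, who proved the
first statement for the regular representation and the factor $L(\FF_2)$. The
plan of our proof is theirs: attach projections to subgroups, prove an
orthogonality relation for commuting subgroups, show that fixing finitely many
points does not change the projections, select points equivariantly, and freeze
dyadic intervals around them. So is the matrix estimate in Example \ref{free}.
There are two main new ingredients. Our projections come from ideals of a maximal
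tensor product which behave well under induction, and this lets us treat all
representations. And in Example \ref{full} we derive the orthogonality from a
spectral gap alone, with no free group present. A qualitative relative of this
use of fullness appears in \cite{BMO}.

We do not treat full factors of type III, and we do not decide whether $F$ is
exact.

\section{Definitions.}
Let $\C=\{0,1\}^{\mathbb N}$ with the lexicographic order. For a finite binary
word $w$ put $\iota_w(z)=wz$. The image of $\iota_w$ is a \emph{cylinder} of
\emph{level} $|w|$. The group $F$ consists of the order preserving homeomorphisms
$g$ of $\C$ for which there is an integer $\ell(g)$ such that
\begin{equation}\label{prefix}
|w|\ge \ell(g)\ \Longrightarrow\ g\iota_w=\iota_{w'}\text{ for some }w'
\text{ with }\big||w'|-|w|\big|\le \ell(g).
\end{equation}
The Brown-Thompson groups \cite{Br} embed in $F$: replace each $n$-ary vertex by
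a fixed binary tree with $n$ leaves.

The group $F$ acts on the countable set $\Omega$ of all maps $g\iota_w$. We regard
a cylinder as the element $\iota_w$ of $\Omega$, whose stabiliser consists of the
elements fixing the cylinder pointwise. An \emph{interval} is a nonempty clopen
convex subset of $\C$. A \emph{cut} is a clopen initial segment, possibly empty.
For $G\le F$ and $U$ clopen, $G(U)$ is the subgroup of $G$ fixing $\C\setminus U$
pointwise.

Our II$_1$ factors have separable predual, and \emph{full} means without property
$\Gamma$. We use fullness only through the following statement.

\begin{theorem}[Connes]\label{connes}
A full II$_1$ factor $(N,\tau)$ contains unitaries $u_1,\dots,u_n$ such that both
$$\Psi:z\mapsto\frac1n\sum_i u_i^*zu_i\ \text{ on }L^2(N)\ominus\mathbb C1,
\qquad S=\frac1n\sum_i u_i\otimes\bar u_i\in N\otimes_{\min}\bar N$$
have norm at most some $\kappa<1$.
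\end{theorem}

Indeed, by \cite[Theorem 2.1]{Co} there are finitely many unitaries with
$\|z-\tau(z)\|_2\le C\max_i\|[z,u_i]\|_2$ for all $z$. This gives the first bound
once $1$ is put on the list. Since $N$ is not injective, some list satisfies the
second bound \cite[Section 5]{Co}, \cite[Lemma 2.2]{Ha}. Both strict inequalities
survive when the lists are joined.

Now fix a unital $C^*$-algebra $B$, unitaries $v_1,\dots,v_n\in B$ and a number
$0<\theta<1$. Put $f(t)=\max(t-\theta^2,0)$. For a group $K$ write
$D_K=C^*(K)\otimes_{\max}B$.

\begin{definition}
A $K$-test is an element $x=\frac1n\sum_i a_i\otimes v_i$ of $M_d(D_K)$, where
$d\ge1$ and the $a_i$ are contractions in $M_d(C^*(K))$. Let $I_K$ be the closed
ideal of $D_K$ generated by the entries of $f(x^*x)$, for all $K$-tests $x$. A
representation of $D_K$ is tame if it vanishes on $I_K$, that is, if every
$K$-test has norm at most $\theta$ in it.
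\end{definition}

Let $\sigma$ be a unital representation of $D_G$ on $\Hi$ and put
$\pi(g)=\sigma(g\otimes1)$. For $K\le G$ the algebra $D_K$ acts too. Let $e_K$ be
the projection onto the closure of $\sigma(I_K)\Hi$ and let $p_K=1-e_K$, so that
$p_K\Hi$ is the largest tame subrepresentation for $K$. As the strong limit of an
approximate unit of an ideal, $e_K$ lies in the centre of $\sigma(D_K)''$. In
particular it commutes with $\sigma(B)$. From the definitions,
$$L\le K\ \Rightarrow\ p_K\le p_L,\qquad\quad \pi(g)p_K\pi(g)^*=p_{gKg^{-1}}.$$

\begin{definition}
The representation $\sigma$ is monogamous if $e_Ke_L=0$ whenever the subgroups
$K,L\le G$ commute elementwise.
\end{definition}

The word is borrowed from quantum information: $B$ cannot be strongly entangled
with two commuting systems. Given such $K$ and $L$, a $K$-test $x$ and an $L$-test
$y$, we let
$$X=\sigma(x^*x),\qquad Y=\sigma(y^*y)$$
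act on $\Hi\otimes\mathbb C^d\otimes\mathbb C^{d'}$, each using its own matrix
leg. They are positive contractions, and the coefficients $a_i$ of $x$ commute
with those of $y$ and their adjoints.

\begin{lemma}\label{criterion}
Suppose that $f(X)\sigma(c)f(Y)=0$ for all such $X,Y$ and all $c$ in a set with
dense span in $B$. Then $\sigma$ is monogamous.
\end{lemma}
\begin{proof}
Let $\alpha$ and $\beta$ be entries of $\sigma(f(x^*x))$ and $\sigma(f(y^*y))$. By
hypothesis $\alpha\sigma(B)\beta=0$. For $k\in K$, $l\in L$ and $c\in B$ we get
$\alpha\pi(k)\sigma(c)\pi(l)\beta=\pi(l)\alpha\sigma(c)\beta\pi(k)=0$. Hence
$\sigma(I_K)\sigma(I_L)=0$.
\end{proof}

\section{Some monogamous representations.}
In this section $G$ is any group.

\begin{example}\label{free}
Let $B=C^*_r(\FF_n)$ with $n\ge2$, and let $v_i=\lambda(s_i)$ be the generators. Put
$q=2n-1$ and $\rho=\|\frac1n\sum_i v_i\|=2\sqrt{n-1}/n$ (see \cite{AO}). We claim
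that \emph{if $\theta>\rho q^{1/4}$ then every $\sigma$ is monogamous}.

Let $B_r\subset\FF_n$ be the ball of radius $r$, so that $|B_r|\le2q^r$. Let $T_r$
be the matrix with $\lambda(g^{-1}h)$ in row $h$ and column $g$, for $g,h\in B_r$.
We recall from \cite[Proposition 3.1]{JW} why
\begin{equation}\label{gram}
\|T_r\|\le2(r+1)|B_r|^{1/2}.
\end{equation}
As a scalar matrix, $T_r$ has a $1$ in row $(h,w')$ and column $(g,w)$ when
$w'=g^{-1}hw$. Write $g=ab$ and $h=ab'$, with $a$ the longest common prefix. If $w$
begins with $b'^{-1}$, the row is determined by the column, $|a|$ and $|b'|$.
Otherwise $w'$ begins with $b^{-1}$, and the column is determined by the row, $|a|$
and $|b|$. Every row and column has $|B_r|$ ones, so the Schur test applied to each
of the two kinds of entries gives \eqref{gram}.

Write $v_g=\sigma(\lambda(g))$, fix $c\in\FF_n$ and put $r=2k+|c|$. Expand
$X^k=\sum_g A_gv_g$ and $v_cY^k=\sum_hA'_hv_h$, with $g,h\in B_r$. The number
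$\|A_g\|$ is at most the coefficient of $\lambda(g)$ in
$|\frac1n\sum_iv_i|^{2k}$. Hence $\sum_g\|A_g\|^2\le\rho^{4k}$, and likewise for
$A'$. The $A_g^*$, the $A'_h$ and the $v$'s form three mutually commuting families,
so
$$X^kv_cY^k=\sum_{g,h}A_g^*A'_h\,v_{g^{-1}h}=\sum_{g,h}A'_h\,v_{g^{-1}h}\,A_g^*.$$
The last sum is a row times $\sigma(T_r)$ times a column. Since
$f(t)t^{-k}\le\theta^{-2k}$ on $(0,1]$, we find
$$\|f(X)v_cf(Y)\|\le\theta^{-4k}\rho^{4k}\|T_r\|
=O\big(k\,(\rho^4q/\theta^4)^k\big).$$
Let $k\to\infty$ and apply Lemma \ref{criterion}.
\end{example}

\begin{example}\label{full}
Let $N$, $u_i$ and $\kappa$ be as in Theorem \ref{connes}. Take $B=N^{op}$ and
$v_i=u_i^{op}$, and write the action of $B$ as right multiplication. Choose an
integer $r\ge2$ with $(2er)^2\kappa^{r-1}<1$ and put $\theta^2=1-1/r$. We claim that
\emph{$\sigma$ is monogamous whenever $N$ acts normally}.

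Expanding the powers gives $X^k\xi=\E[A\xi s]$ and $Y^l\xi=\E[A'\xi t]$. Here
$s=u_{i_1}u_{j_1}^*\cdots u_{i_k}u_{j_k}^*$ has independent uniform indices, and
the contraction $A$ is the corresponding word in the coefficients of $x$. The pair
$(A',t)$ is obtained in the same way from $y$. Note that $A'$ commutes with $X$.

Let $\eta$ be a bounded vector, so $\|\eta z\|\le C\|z\|_2$ for all $z\in N$. Such
vectors are dense by normality. Let $c\in N$ be unitary and let $R_c$ be right
multiplication by $c$. We first show that
\begin{equation}\label{decay}
\|X^kR_cY^l\eta\|^2\le C^2(\kappa^{2k}+\kappa^{2l}).
\end{equation}
Let $(A,s)$ now describe $X^{2k}$, independently of $(A',t)$. Moving $A'$ to the
left and using convexity,
$$\|X^kR_cY^l\eta\|^2\le\E\|X^k(\eta tc)\|^2=\E\langle A\eta\,tcs,\eta\,tc\rangle .$$
There is $z_A\in L^2(N)$ with $\|z_A\|_2\le C^2$ and
$\langle A\eta z,\eta\rangle=\tau(z_Az)$ for all $z\in N$. The last inner product
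is then $\tau(t^*z_At\cdot csc^*)$. The average of $t^*z_At$ over $t$ is
$\tau(z_A)+(\Psi^*\Psi)^l(z_A-\tau(z_A))$, which is within $C^2\kappa^{2l}$ of
$\tau(z_A)$ in $L^2(N)$. So the right hand side is at most
$C^2(\E|\tau(s)|+\kappa^{2l})$. Finally
$\E|\tau(s)|^2=(\tau\otimes\bar\tau)((SS^*)^{2k})\le\kappa^{4k}$, and
\eqref{decay} follows.

This estimate holds only on bounded vectors, so we cannot divide by $Y^l$ as we
did in Example \ref{free}. We use instead the polynomials
$$P_m(\lambda)=\sum_{i=0}^m\binom{rm}{i}(1-\lambda)^i\lambda^{rm-i}.$$
This is the probability of at most $m$ failures in $rm$ trials with success
probability $\lambda$. So $0\le P_m\le1$ on $[0,1]$, and $P_m$ converges pointwise to
the function $h$ equal to $0$ below $\theta^2$, to $1/2$ at $\theta^2$, and to $1$
above it. Every monomial of $P_m$ has degree at least $(r-1)m$, and the absolute
values of the coefficients add up to at most
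$2^m\sum_{i\le m}\binom{rm}i\le(2er)^m$. By \eqref{decay},
$$\|P_m(X)R_cP_m(Y)\eta\|\le\sqrt2\,C\,\big((2er)^2\kappa^{r-1}\big)^m
\longrightarrow0.$$
Taking strong limits gives $h(X)R_ch(Y)=0$. Since $f=fh$, Lemma \ref{criterion}
applies.
\end{example}

The next two sections show that for subgroups of $F$ a monogamous representation
is tame.

\section{The essential points of a family of clopen sets.}
Let $\Y$ be the set of all families $y$ of nonempty clopen subsets of $\C$ in which
any two members meet. It is a compact metrisable $F$-space, being closed in a
countable product of copies of $\{0,1\}$. We attach points of $\C$ to such a family
in a canonical way.

\begin{proposition}\label{points}
There are $F$-equivariant Borel maps $z_1,z_2,\ldots:\Y\to\C$ such that, for every
$y\in\Y$, each member of $y$ contains some $z_i(y)$.
\end{proposition}

This rests on an equivariant form of the piercing theorem of Gy\'arf\'as and Lehel
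\cite{GyL}. Call a set of $k$-tuples of intervals \emph{scattered} if, in each of
the $k$ coordinates, the intervals of its different members are disjoint.

\begin{lemma}\label{pierce}
Fix $k\ge1$ and $\nu\ge0$. To every family $\A$ of $k$-tuples of intervals with no
scattered subset of size $\nu+1$ one can assign a list of points of $\C$, of length
depending only on $k$ and $\nu$, such that each tuple in $\A$ has a coordinate
containing a listed point. The assignment is Borel and $F$-equivariant.
\end{lemma}
\begin{proof}
We use induction on $k$. Put $m=k(\nu+1)^2$. For $k\ge2$, call a subfamily of $\A$
\emph{large} if its projection to the first $k-1$ coordinates has a scattered subset
of size $m$. For $k=1$, large means nonempty. Let $t_0=\min\C$. Given $t_j$, let
$S_j$ be the set of $t\in\C$ such that the tuples with last coordinate inside
$(t_j,t]$ form a large family. Put $t_{j+1}=\inf S_j$, where
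$\inf\emptyset=\max\C$. These points are Borel, equivariant functions of $\A$.

Suppose that $S_0,\dots,S_\nu$ are all nonempty. For $j=\nu,\nu-1,\dots,0$ choose a
finite large family $\A_j$ whose last coordinates lie to the right of $t_j$ and, if
$j<\nu$, to the left of all last coordinates of $\A_{j+1}$. This is possible because
the latter begin strictly after $t_{j+1}=\inf S_j$. If $k=1$ we have $\nu+1$ disjoint
intervals, a contradiction.

If $k\ge2$, take each $\A_j$ to consist of $m$ tuples that are scattered in the first
$k-1$ coordinates, and pick one tuple at random from each. Between two families of
$m$ disjoint intervals there are at most $2m$ intersecting pairs, since such a pair
is determined by the left endpoint of its intersection. So the chosen tuples fail to
be scattered with probability at most $\binom{\nu+1}2(k-1)\frac2m<1$. This is again a
contradiction.

Hence $t_0\le\dots\le t_{\nu+1}=\max\C$. Put these points on the list. If the last
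coordinate of a tuple contains none of them, it lies in some $(t_j,t_{j+1})$. For
each $j$ such tuples do not form a large family, since the last coordinates of
finitely many of them lie in $(t_j,t]$ for some $t<t_{j+1}$. If $k=1$ there are thus
no such tuples. If $k\ge2$, apply the induction hypothesis, with $m-1$ in place of
$\nu$, to the projection of each of these $\nu+1$ families.
\end{proof}

\begin{proof}[Proof of Proposition \ref{points}]
Let $\A_k(y)$ be the family of $k$-tuples of intervals whose union belongs to $y$.
Consider a scattered subset of size $m$. For any two of its members some coordinate
of one meets some coordinate of the other. Each of the $k^2$ pairs of coordinates
accounts for at most $2m$ such meetings. So $\binom m2\le2mk^2$, that is,
$m\le4k^2+1$. Apply Lemma \ref{pierce} to $\A_k(y)$ for each $k$ and concatenate the
lists.
\end{proof}

We now cover the points $z_i(y)$ by finitely many cylinders in an almost equivariant
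way. Let $\Omega_f$ be the set of finite subsets of $\Omega$.

\begin{proposition}\label{freeze}
There are Borel maps $\mu_j:\Y\to{\rm Prob}(\Omega_f)$ such that
\begin{enumerate}
\item every $\J$ in the support of $\mu_j(y)$ is a set of disjoint cylinders whose
union meets every member of $y$;
\item $\|g\mu_j(y)-\mu_j(gy)\|_1\to0$ as $j\to\infty$, for all $g\in F$ and $y\in\Y$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $Z=\{z_i(y):i\ge1\}$. A \emph{block} is a maximal cylinder containing at most one
point of the set $\{z_1(y),\dots,z_j(y)\}$. The blocks form a finite partition of
$\C$. Discard those that miss $Z$ and keep those that contain at least two points of
$Z$. If a block meets $Z$ in a single point, replace it by the cylinder containing
that point and lying $k$ levels deeper, where $k$ is uniform in $\{1,\dots,j\}$ and
chosen independently for each block. Let $\mu_j(y)$ be the law of the resulting set
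of cylinders. It is a Borel function of $y$. The cylinders cover $Z$, which gives
(1).

Fix $g$ and $y$, and consider the finitely many cylinders $P$ of level $\ell(g)$ that
meet $Z$. By \eqref{prefix}, $g$ maps the tree of subcylinders of $P$ isomorphically
onto that of $gP$.

If $P$ contains two points of $Z$, then for large $j$ every block that meets $P$ lies
inside $P$, and the same holds for $gP$ and $gy$. So $g$ carries the construction
inside $P$ exactly onto the construction for $gy$ inside $gP$.

If $P\cap Z=\{z\}$, the block containing $z$ contains $P$ and decreases with $j$. So
it is eventually constant, and then meets $Z$ only in $z$. The level of the cylinder
chosen around $z$ is uniform on $j$ consecutive integers, the first of which does not
depend on $j$. The same is true around $gz$, and $g$ shifts levels inside $P$ by a
constant. Hence $P$ contributes $O(1/j)$ to the distance in (2).
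\end{proof}

\section{Absence of spectral gap.}
We can now state and prove the main result.

\begin{theorem}\label{main}
Let $G$ be a subgroup of $F$ and $\pi$ a unitary representation of $G$.
\begin{enumerate}
\item Let $M=\pi(G)''\mathbin{\overline\otimes}B(\ell^2)$, let $p\in M$ be a
projection and let $N\subset pMp$ be a unital von Neumann subalgebra which is a full
II$_1$ factor. Then no state on $pMp$ is invariant under conjugation by the unitaries
of $N$. In particular there is no conditional expectation, normal or not, from $pMp$
onto $N$.
\item Let $v$ be a representation of $\FF_n=\langle s_1,\dots,s_n\rangle$, $n\ge2$,
which commutes with $\pi$ and is weakly contained in the regular representation. Then
for all contractions $a_i\in C^*(G)$,
$$\Big\|\sum_{i=1}^n\pi(a_i)v(s_i)\Big\|\le2\sqrt{n-1}\,(2n-1)^{1/4}<3n^{3/4}.$$
\end{enumerate}
\end{theorem}

We divide the proof into a series of lemmas. In all of them $B$, $v_i$ and $\theta$
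are arbitrary, $G\le F$, and $\sigma$ is a representation of $D_G$ on $\Hi$.

Suppose that $K\le G$ acts on a countable set $\Lambda$, with stabilisers
$K_\omega$. Let $\tilde\sigma$ be the representation of $D_K$ on
$\Hi\otimes\ell^2(\Lambda)$ given by
$\tilde\sigma(g\otimes b)(\xi\otimes\delta_\omega)
=\sigma(g\otimes b)\xi\otimes\delta_{g\omega}$.

\begin{lemma}\label{induction}
Let $\xi\in\Hi$. Suppose there are vectors
$\zeta_j\in\bigoplus_{\omega}p_{K_\omega}\Hi\otimes\delta_\omega$ with
$$\langle\tilde\sigma(g\otimes b)\zeta_j,\zeta_j\rangle\longrightarrow
\langle\sigma(g\otimes b)\xi,\xi\rangle\qquad(g\in K,\ b\in B).$$
Then $\xi\in p_K\Hi$.
\end{lemma}
\begin{proof}
The direct sum is $D_K$-invariant, and we check that it is tame. We may assume that
$\Lambda=K/L$. Choose coset representatives $s$. The map
$\eta\otimes\delta_{sL}\mapsto\pi(s)\eta\otimes\delta_{sL}$ identifies
$p_L\Hi\otimes\ell^2(K/L)$ with the direct sum. Then $B$ acts on the first factor,
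and $a\in M_d(C^*(K))$ acts as the matrix $[\pi(E_L(s^{-1}at))]_{s,t}$, where
$E_L:C^*(K)\to C^*(L)$ is the canonical expectation.

The same formula, with a faithful representation of $C^*(L)$ in place of $\pi$,
describes an induced representation of $K$. So if $a$ is a contraction, every finite
corner of $[E_L(s^{-1}at)]$ is a contraction over $C^*(L)$. Thus the finite corners of
a $K$-test are $L$-tests. They act on $p_L\Hi$, where they have norm at most $\theta$.

The positive functionals defined by the $\zeta_j$ therefore vanish on $I_K$. They are
bounded and converge on a dense subspace to the functional defined by $\xi$. So that
functional vanishes on $I_K$, and $\sigma(I_K)\xi=0$.
\end{proof}

\begin{lemma}\label{puncture}
If $K\le G$ and $K_t$ is the stabiliser in $K$ of a cut $t$, then $p_{K_t}=p_K$.
\end{lemma}
\begin{proof}
We may assume $t\ne\emptyset$. For a cut $s$ put
$$P(s)=\bigvee\{p_{K_o}:o\in Kt,\ o\supsetneq s\}.$$
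These projections decrease as $s$ increases and commute with $\sigma(B)$. They satisfy
$P(\C)=0$, $P(\emptyset)\ge p_{K_t}$ and $\pi(g)P(s)\pi(g)^*=P(gs)$ for $g\in K$.

Write an interval as a difference of cuts, $J=s_+\setminus s_-$, and put
$Q(J)=P(s_-)-P(s_+)$. The projections $Q(J)$ for the cylinders of a given level are
orthogonal and add up to $P(\emptyset)$.

Let $K^J$ be the pointwise stabiliser of $J$ in $K$. It fixes every cut $o$ with
$s_-\subset o\subset s_+$, so $p_{K_o}\le p_{K^J}$ for these cuts. Also $P(s_+)$
commutes with $\sigma(D_{K^J})$, and hence with $p_{K^J}$. The range of $Q(J)$ is the
closed span of the spaces $(1-P(s_+))p_{K_o}\Hi$ with $o\in Kt$ and
$s_-\subsetneq o\subset s_+$. It follows that $Q(J)\le p_{K^J}$.

For $\xi\in P(\emptyset)\Hi$ define a vector of $\Hi\otimes\ell^2(\Omega)$ by
$$\zeta_j=\frac1{\sqrt j}\sum_{k=1}^j\ \sum_{J\text{ of level }k}
Q(J)\xi\otimes\delta_J .$$
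Then $\langle\tilde\sigma(g\otimes b)\zeta_j,\zeta_j\rangle
=\frac1j\sum_J\langle\sigma(g\otimes b)Q(J)\xi,\xi\rangle$. The sum runs over the
cylinders with level in $[1,j]$ which $g$ sends, as elements of $\Omega$, to cylinders
with level in $[1,j]$. By \eqref{prefix}, each level $k$ with
$\ell(g)<k\le j-\ell(g)$ contributes $\frac1j\langle\sigma(g\otimes b)\xi,\xi\rangle$.
Each remaining level contributes at most $\frac1j\|b\|\|\xi\|^2$ in absolute value.
Lemma \ref{induction} now gives $p_{K_t}\le P(\emptyset)\le p_K$. The reverse
inequality always holds.
\end{proof}

\begin{lemma}\label{commute}
The projections $e_{G(U)}$, for $U\subset\C$ clopen, commute with each other.
\end{lemma}
\begin{proof}
Given $U$ and $V$, let $K$ be the subgroup of $G(V)$ fixing the finitely many cuts that
bound the maximal intervals of $U$. Applying Lemma \ref{puncture} repeatedly gives
$e_K=e_{G(V)}$. Since $K$ normalises $G(U)$, the projection $e_{G(U)}$ commutes with
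$\sigma(D_K)$, and so with $e_K$.
\end{proof}

\begin{lemma}\label{tame}
If $\sigma$ is monogamous, then it is tame.
\end{lemma}
\begin{proof}
By Lemma \ref{commute} there is a projection valued measure $Q$ on the space of all
families of clopen sets, with $Q(\{y:U\in y\})=e_{G(U)}$. It commutes with $\sigma(B)$
and is covariant for $\pi$. If $U\cap V=\emptyset$, which includes the case
$U=V=\emptyset$, then $G(U)$ and $G(V)$ commute, so $e_{G(U)}e_{G(V)}=0$. Therefore
$Q$ is concentrated on $\Y$.

Take the maps $\mu_j$ of Proposition \ref{freeze}. For $\xi\in\Hi$ put
$$\zeta_j=\sum_{\J\in\Omega_f}\Big(\int_\Y\mu_j(y)(\J)^{1/2}\,dQ(y)\Big)\xi
\otimes\delta_{\J}.$$
Let $\J$ be a finite set of disjoint cylinders, and let $U$ be the complement of their
union. An element of $G$ that permutes the members of $\J$ preserves their order, so
the stabiliser of $\J\in\Omega_f$ is $G(U)$. If $\mu_j(y)(\J)>0$ then $U\notin y$, by
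Proposition \ref{freeze}(1). So the $\J$-component of $\zeta_j$ lies in
$p_{G(U)}\Hi$, as Lemma \ref{induction} requires.

By covariance,
$$\langle\tilde\sigma(g\otimes b)\zeta_j,\zeta_j\rangle
=\Big\langle\sigma(g\otimes b)\Big(\int h_j\,dQ\Big)\xi,\xi\Big\rangle,\qquad
h_j(y)=\sum_\J\sqrt{\mu_j(y)(\J)\,\mu_j(gy)(g\J)}.$$
We have $0\le h_j\le1$, and $h_j\to1$ pointwise by Proposition \ref{freeze}(2).
Dominated convergence and Lemma \ref{induction} give $\xi\in p_G\Hi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For (2), we may assume that the bound is less than $n$, that is, $\rho q^{1/4}<1$. By
Example \ref{free} and Lemma \ref{tame} the norm is at most $n\theta$ for every
$\theta\in(\rho q^{1/4},1)$.

For (1), take $u_i$ and $\theta<1$ as in Example \ref{full}. The algebras $M$ and $N$
act normally on $L^2(M)p$, on the left and on the right. Using the matrix units of
$B(\ell^2)$, write this space as $\Hi\otimes\ell^2$, with $\pi(G)''$ and $N$ acting on
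$\Hi$. The resulting representation of $C^*(G)\otimes_{\max}N^{op}$ on $\Hi$ is
monogamous by Example \ref{full}, and so tame by Lemma \ref{tame}.

By Kaplansky's theorem each $u_i^*$ is a strong limit of images of contractions from
the algebras $M_d(C^*(G))$. Hence
\begin{equation}\label{gap}
\Big\|\frac1n\sum_iu_i^*\xi u_i\Big\|\le\theta\|\xi\|\qquad(\xi\in L^2(M)p).
\end{equation}
Suppose that $pMp$ has a state invariant under the $u_i$. By Day's convexity argument
it has normal states that are almost invariant in norm. By the Powers-St\o rmer
inequality their square roots are unit vectors $\xi_k\in pL^2(M)p$ with
$\|u_i^*\xi_ku_i-\xi_k\|\to0$ for all $i$. This contradicts \eqref{gap}. Finally, a
conditional expectation onto $N$ followed by the trace would be an invariant state.
\end{proof}

\begin{corollary}
No type II factor generated by a unitary representation of $F$ is full. Every II$_1$
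subfactor of the non-amenable factor $L(F)$ has property $\Gamma$.
\end{corollary}
\begin{proof}
A full factor of type II has a full II$_1$ corner, and every subfactor of $L(F)$ is the
range of a conditional expectation.
\end{proof}

Following \cite{Pi}, a subset of a group is \emph{completely Sidon} with constant $C$
if, for any distinct elements $g_1,\dots,g_n$ of it and any matrices $b_i$, the norm of
$\sum s_i\otimes b_i$ over $C^*(\FF_n)$ is at most $C$ times the norm of
$\sum g_i\otimes b_i$ over the full $C^*$-algebra of the group.

\begin{corollary}
Let $U^{(k)}_1,\dots,U^{(k)}_n$ be independent Haar unitaries of size $k$. Almost
surely, for all contractions $a_i\in C^*(F)$,
$$\limsup_{k\to\infty}\Big\|\sum_{i=1}^na_i\otimes U_i^{(k)}\Big\|\le3n^{3/4}.$$
Consequently no $C^*$-subalgebra of $C^*(F)$ has $C^*(\FF_2)$ as a quotient, and a
completely Sidon subset of $F$ with constant $C$ has at most $81C^4$ elements.
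\end{corollary}
\begin{proof}
We may assume $n\ge2$. By \cite{CM}, almost surely the norm of every $*$-polynomial in
the $U_i^{(k)}$ converges to its norm in $C_r^*(\FF_n)$. Then the algebra
$\prod_kM_k(C^*(F))/\bigoplus_kM_k(C^*(F))$ contains commuting copies of $C^*(F)$ and
$C^*_r(\FF_n)$. Represent it faithfully and apply Theorem \ref{main}(2).

On the other hand $\|\sum_is_i\otimes U_i\|=n$ over $C^*(\FF_n)$ for all unitary
matrices $U_i$, as one sees from the representation $s_i\mapsto\bar U_i$. A completely
Sidon set with $n$ elements therefore has $n\le3Cn^{3/4}$. If $C^*(\FF_2)$ were a
subquotient of $C^*(F)$, we could lift the generators of
$C^*(\FF_n)\subset C^*(\FF_2)$ to contractions $a_i$. This would give $n\le3n^{3/4}$
for every $n$, which is false for $n>81$.
\end{proof}

\end{document}
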